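\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nab}{\nabla^{\rm ab}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

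\begin{document}

\title{Widths of resonances without energy-level crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an $N\times N$ semiclassical system of one-dimensional Schr\"odinger operators whose electronic levels do not cross, with a bonding level lying above open ones. For almost every potential in a large class of rational matrices, we obtain the asymptotics of the widths of the resonances, with the exact exponential rate and the exact prefactor. The leading term is a non-trivial combination, with integer coefficients, of exponentials of complex actions. Neither the gaps nor the couplings are supposed small, and nothing is assumed on the Stokes lines. The same method extends the Dykhne formula to all the transition probabilities of a generic $N$-level adiabatic system, including the multistate Landau--Zener model.
\end{abstract}

\maketitle

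\section{Introduction}

This paper deals with the life-time of a diatomic molecule that dissociates by passing from a bonding electronic level to a lower one. In the Born--Oppenheimer approximation the process is described by a system $h^2D_x^2+V(x)$. The levels are the eigenvalues of the symmetric matrix $V(x)$, and the decay rate is measured by the imaginary part (the width) of a resonance.

When two levels cross at a classically allowed point and interact through a term of order $h$, Fujii\'e, Martinez and Watanabe \cite{FMW} found widths of order $h^2$, with an oscillating coefficient. Degenerate crossings were then treated in \cite{AFH}. For crossings in the forbidden region we refer to \cite{As, GM1}. A real crossing is exceptional, however, since the eigenvalues of a generic symmetric matrix depending on one variable stay apart. The molecule must then tunnel in momentum, and the widths are exponentially small. Upper bounds of this kind go back to Martinez \cite{Ma} and Nakamura \cite{Na}. The asymptotic formulas of \cite{Ba, GM2} concern particular two-level models with a small interaction.

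The same difficulty is well known for the adiabatic equation $ih\psi'=H(x)\psi$. For two levels, Dykhne \cite{Dy} expressed the transition probability by an action integral around a complex crossing point, and this was proved in \cite{JKP}. Hwang and Pechukas \cite{HP} observed that the argument breaks down for more levels, because suitable integration paths need not exist. Joye \cite{Jo} obtained asymptotics when they do exist, in particular for certain transitions through narrow avoided crossings. For gaps of arbitrary size, a rule was proposed on numerical grounds in \cite{WM}.

Here we solve both problems for any number of levels and for generic rational coefficients. The answer involves the additional Stokes lines discovered by Berk, Nevins and Roberts \cite{BNR}. They were applied to three-level transitions in \cite{AKT}, and organized into spectral networks by Gaiotto, Moore and Neitzke \cite{GMN}. The graph and the algebraic connection rules that we use are those of \cite{GMN} (see also \cite{HN}), and finiteness statements close to Lemma \ref{graph} are in \cite{Ku}. These rules are usually derived by supposing that the WKB series are Borel summable (see \cite{Ni} for a proof of summability in order two, and \cite{Ne} for a class of higher order equations). We make no use of summability.

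The proof has two steps. We first look for a non-holomorphic change of unknown, after which each off-diagonal entry of the system vanishes along its own family of curves. These entries are then negligible except near a finite graph, and the connection rules follow with an arbitrarily small exponential error. This step is inspired by the way in which trees arise from the Maurer--Cartan equation in \cite{Fu, CLM}. It gives the width as a sum of exponentials whose integer coefficients count trees with signs.

Such a sum could be zero, and the second step shows that it is not. The point is that the integers do not change under small holomorphic perturbations of the system. We use as a perturbation an exponentially weak rational approximation of a point interaction between the bonding level and an open one. The width that it produces can be computed, and is too large for all the integers to vanish.

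The paper is organized in the following way. The results are stated in section 2. Section 3 contains the geometric background. The change of unknown is constructed in section 4, and the connection formulas are derived in section 5. In section 6 we locate the resonances, and in section 7 we obtain their widths. Section 8 is devoted to the adiabatic equation.

\section{Assumptions and results}

We consider on $L^2(\R;\C^N)$, $N\geq 2$, the operator
\be
\label{P}
P=h^2D_x^2+V(x),\qquad D_x=-i\frac{d}{dx},
\ee
and we study its resonances near a fixed real energy $E_0$, as $h\to0_+$.

{\bf Assumption (A1)} $V=\widetilde V/q$, where $q$ is a real polynomial of degree $d\geq1$ whose zeros are non-real and of multiplicity at least $3$, and $\widetilde V$ is a real symmetric matrix of polynomials of degree at most $d$.

{\bf Assumption (A2)} The eigenvalues $V_1<\dots<V_N$ of $V$ are simple on $\R\cup\{\infty\}$. One has $V_j(\infty)\neq E_0$, and $V_j'(x)\neq0$ whenever $V_j(x)=E_0$. Among all the connected components of the sets $\{x\in\R\,;\,V_j(x)\leq E_0\}$, exactly one is bounded. It is an interval $[a,c]$, and it belongs to a level $j_0\geq2$.

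Thus there is one well, and the levels below it are open. They may have barriers. We set $\Omega:=\C\setminus q^{-1}(0)$, and we introduce the complex characteristic set,
$$
\Sigma(E):=\{(x,\xi)\in\Omega\times\C\,;\,\det(\xi^2+V(x)-E)=0\},\qquad \Sigma:=\Sigma(E_0).
$$

{\bf Assumption (A3)} At each zero of $q$, the eigenvalues of $\widetilde V$ are simple and non-zero. The curve $\Sigma$ is smooth, and its projection on $\Omega$ has only simple ramification points.

A cycle $\gamma$ of $\Sigma$ can be followed on $\Sigma(E)$ for $E$ near $E_0$, and its action is
$$
Z(\gamma,E):=\int_\gamma\xi\,dx,\qquad Z(\gamma):=Z(\gamma,E_0).
$$
It vanishes if the class of $\gamma$ is invariant under $\iota:(x,\xi)\mapsto(x,-\xi)$.

{\bf Assumption (A4)} If $\gamma\in H_1(\Sigma;\Z)$ and $Z(\gamma)=0$, then $\iota\gamma=\gamma$.

We will see that (A3) and (A4) hold for almost every $\widetilde V$. For $R$ large, we consider the two contours,
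\be
\label{contours}
\Gamma_\pm:=(-R-e^{\pm i\pi/4}\R_+)\cup[-R,R]\cup(R+e^{\pm i\pi/4}\R_+).
\ee
As usual (see \cite{AC}), $E$ near $E_0$ is a resonance if $Pu=Eu$ has a non-zero solution in $L^2(\Gamma_+)$, and we then write $E\in{\rm Res}(P)$. With the notations of \cite{FMW}, we set
$$
\cA(E):=\int_{a(E)}^{c(E)}\sqrt{E-V_{j_0}(x)}\,dx,\qquad e_k(h):=\cA^{-1}\Big((k+\tfrac12)\pi h\Big),
$$
$$
{\mathcal D}_h(\delta_0,C_0):=[E_0-\delta_0,E_0+\delta_0]-i[0,C_0h],
$$
where $a(E)$, $c(E)$ are the ends of the well at energy $E$. Our main result is the following.

\begin{theorem}
\label{main}
Assume (A1)--(A4). There exist $\delta_0>0$, $r\geq1$, cycles $\gamma_1,\dots,\gamma_r$ of $\Sigma$ and non-zero integers $n_1,\dots,n_r$, with
$$
\im Z(\gamma_1)=\dots=\im Z(\gamma_r)>0,\qquad 0\leq\re Z(\gamma_1)<\dots<\re Z(\gamma_r)<2\cA(E_0),
$$
such that, for any $C_0>0$ and for $h$ small enough,
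$$
{\rm Res}(P)\cap{\mathcal D}_h(\delta_0,C_0)=\{E_k(h)\,;\,k\in\Z\}\cap{\mathcal D}_h(\delta_0,C_0),
$$
where, uniformly in $k$, and with $S(E):=\min_\nu\im Z(\gamma_\nu,E)$,
\begin{align}
\label{reE}
\re E_k&=e_k+\cO(h^2),\\
\label{imE}
\im E_k&=-\frac{h}{4\cA'(e_k)}\sum_{\nu=1}^r n_\nu\,e^{iZ(\gamma_\nu,e_k)/h}+\cO\big(h^2e^{-S(e_k)/h}\big).
\end{align}
\end{theorem}

\begin{remark}
The rate $S$ is exact. Indeed, let $h_k$ be defined by $e_k(h_k)=E_0$. The sequence $\sum_\nu n_\nu e^{i\re Z(\gamma_\nu)/h_k}$ has distinct frequencies modulo $2\pi$, so its mean square is $\sum n_\nu^2\geq1$. Hence $|\im E_k(h_k)|$ is exactly of order $h_ke^{-S(E_0)/h_k}$ for a set of $k$ of positive lower density. When $r>1$ the sum oscillates, and it may be small for particular $k$, like the coefficient found in \cite{FMW}.
\end{remark}

\begin{remark}
The cycles and the integers result from a finite procedure. One draws the graph of section \ref{trees}, attaches unipotent matrices to its edges as in section \ref{connection}, multiplies them along the real axis, and performs the division \eqref{division}.
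\end{remark}

We now turn to the adiabatic equation $ih\psi'=H(x)\psi$ in $\C^N$.

{\bf Assumption (B1)} $H=\widetilde H/q$, where $q$ is a real polynomial whose zeros are non-real and of multiplicity at least $2$ (the case $q=1$ is allowed), and $\widetilde H$ is a polynomial of degree $d\geq\max(1,\deg q)$ with Hermitian coefficients. The eigenvalues of $H(x)$ are simple for real $x$.

{\bf Assumption (B2)} The leading coefficient of $\widetilde H$, and its values at the zeros of $q$, have simple eigenvalues. The curve $\Sigma:=\{(x,\xi)\in\Omega\times\C\,;\,\det(\xi+H(x))=0\}$ is smooth, with simple ramification points. The map $Z:\gamma\mapsto\int_\gamma\xi\,dx$ is injective on $H_1(\Sigma;\Z)$.

Let $\pi_j(x)$ be the eigenprojectors of $H(x)$, and $U(x,y)$ the propagator. Since $\pi_j'$ is integrable on $\R$, we can define the transition probabilities,
$$
{\mathcal P}_{jk}(h):=\lim_{x\to+\infty}\|\pi_j(x)U(x,-x)\pi_k(-x)\|^2.
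$$
For a path $\gamma$ in $\Sigma$ avoiding the ramification points, we denote by $G_\gamma$ the parallel transport of eigenvectors along $\gamma$ for the connection $\pi_jd$. It does not depend on $h$, and it is a non-zero number once unit eigenvectors are chosen at both ends.

\begin{theorem}
\label{dykhne}
Assume (B1)--(B2), and let $j\neq k$. There exist $r\geq1$, non-zero integers $n_1,\dots,n_r$ and paths $\gamma_1,\dots,\gamma_r$ in $\Sigma$, going from the level $k$ to the level $j$ above $x=0$, whose actions are distinct and have the same imaginary part $S_{jk}>0$, such that
$$
{\mathcal P}_{jk}(h)=e^{-2S_{jk}/h}\Big(\Big|\sum_{\nu=1}^r n_\nu G_{\gamma_\nu}e^{i\re Z(\gamma_\nu)/h}\Big|^2+\cO(h)\Big).
$$
\end{theorem}

\begin{proposition}
\label{generic}
For fixed $N$, $q$, $d$ and $E_0$, Assumptions (A3) and (A4) hold for Lebesgue almost every $\widetilde V$, and (B2) holds for almost every Hermitian (or real symmetric) $\widetilde H$.
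\end{proposition}

\begin{remark}
With $q=(1+x^2)^n$, $n\geq3$, the entries of $V$ are arbitrary trigonometric polynomials of degree $n$ in $2\arctan x$. Our potentials are therefore dense among the continuous ones on $\R\cup\{\infty\}$. With $q=1$ and $d=1$, Theorem \ref{dykhne} applies to almost every multistate Landau--Zener model $H=H_0+xH_1$. We make no claim for non-generic coefficients, or for coefficients that are analytic only near $\R$.
\end{remark}

\section{Background}

\subsection{The first order system}

Both problems can be written $h\psi'=A(x)\psi$. In the adiabatic case $A=-iH$, while in the Schr\"odinger case,
$$
\psi=\begin{pmatrix}u\\ hu'\end{pmatrix},\qquad A=\begin{pmatrix}0&1\\ V-E&0\end{pmatrix}\in\mathfrak{sp}(2N,\C).
$$
The eigenvalues of $A(x)$ are the numbers $\lambda=i\xi$ with $(x,\xi)$ on the characteristic set. We number its sheets locally, and we denote by $\lambda_j$, $L_j$, $\pi_j$ the eigenvalues, eigenlines and eigenprojectors. In the Schr\"odinger case, the vectors
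\be
\label{frame}
\xi^{-1/2}(e,i\xi e),\qquad (\xi^2+V-E)e=0,\quad {}^te\,e=1,
\ee
are parallel for $\pi_jd$, so that $G_\gamma=\pm1$ for every closed $\gamma$.

The geometric objects of this section are all defined at $E=E_0$. The projections of the ramification points form a finite set $T$ of {\it turning points}. Several ramification points may lie above the same $p\in T$. A {\it type} is an ordered pair $(j,k)$ of distinct sheets. Near $p$ we call it {\it singular} if the two sheets meet at $p$, and {\it regular} otherwise. For a singular type, $(\lambda_j-\lambda_k)^2$ is holomorphic with a simple zero at $p$.

The ends of $\Omega$ are the neighbourhoods of $\infty$ and of the zeros $w$ of $q$. We measure vectors and forms with the metric $(\jx^{-1}+\sum_w|x-w|^{-1})|dx|$, for which the ends are asymptotically cylindrical. In each end, $\lambda_j-\lambda_k$ is a power of $x$ or of $x-w$, times a holomorphic function with a non-zero limit. Hence there is a smooth $\mu>0$, equal to $|x|^{\kappa_\infty}$ or $|x-w|^{-\kappa_w}$ in the ends, such that one has there,
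\be
\label{ends}
|\lambda_j\,dx|\leq C\mu,\qquad |(\lambda_j-\lambda_k)dx|\geq\mu/C.
\ee
Our assumptions give $\kappa_w>0$ and $\kappa_\infty\geq1$, with $\kappa_\infty\geq2$ if $q=1$. In the Schr\"odinger case, matrices are measured with a Hermitian metric for which the vectors \eqref{frame} are orthonormal in the ends. In both cases, the matrix of $d$ in an eigenframe is bounded in the ends, together with its derivatives.

We write ${\rm dist}$ for the distance associated with $\min_{j\neq k}|\lambda_j-\lambda_k|\,|dx|$. It is complete, and it defines the usual topology of $\Omega$.

\subsection{Stokes trees}
\label{trees}

Let $\theta\in(0,\frac1{10})$. A {\it trajectory} of type $(j,k)$ is an oriented curve, with no turning point in its interior, along which $e^{-i\theta}(\lambda_k-\lambda_j)dx>0$. {\it Stokes trees} are defined inductively:
\begin{itemize}
\item a trajectory issuing from a turning point with a singular type is a tree, called a {\it leaf};
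\item if two trees end at the same point of $\Omega\setminus T$ with types $(j,l)$ and $(l,k)$, $j\neq k$, then their union, followed by a trajectory of type $(j,k)$ (possibly of length zero), is a tree.
\end{itemize}
Three leaves start from each ramification point, at angles $2\pi/3$. The end point $x$ of a tree is its {\it root}. The sum $s$ of the integrals of $(\lambda_k-\lambda_j)dx$ over its edges, each with its own type, belongs to $e^{i\theta}\R_+$, and $\re s$ is the {\it mass} of the tree. Going around the tree defines a path $\gamma$ in $\Sigma$, from the sheet $k$ to the sheet $j$ above $x$, with $s=-iZ(\gamma)$. In particular the mass is $\im Z(\gamma)$.

\begin{lemma}
\label{graph}
For $\theta$ outside a countable set, the following holds.

(a) No tree of positive mass has its root in $T$.

(b) The types of the trees with a given root $x\notin T$ form a strict partial order on the sheets.

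(c) For each $M$, the trees of mass $\leq M$ have a bounded number of leaves. Their roots, with their types, fill finitely many compact arcs of trajectories. These arcs meet $\R$ at finitely many points, and two of them that overlap have the same orientation.
\end{lemma}

\begin{proof}
We first exclude the arguments of the non-zero numbers $-iZ(\gamma)$, where $\gamma$ is closed or has its ends above $T$. This gives (a). It also prevents two trees of types $(j,k)$ and $(k,j)$ from having the same root, and (b) follows.

Locally, the functions $x\mapsto-iZ(\gamma)$, with $\gamma$ joining two sheets above $x$, form a countable family of holomorphic functions. If the roots of two trees sweep a common arc, the corresponding functions $s_1$, $s_2$ have argument $\theta$ on it. If $s_1/s_2$ is constant, it is positive and the orientations agree. If not, the arc lies on the real analytic curve $\im(s_1/s_2)=0$. This curve contains only countably many disjoint arcs, so that countably many $\theta$ are concerned, and we exclude them. In the same way we exclude those $\theta$ for which a trajectory contains a real segment.

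Next we bound the number of leaves. We fix $\rho>0$ small, and call a leaf {\it short} if it stays in the disc $D(p,\rho)$ around its origin. Two short leaves never merge, because three sheets never meet. The other leaves have a mass bounded from below, so there are $\cO(M)$ of them. Deleting the short leaves, we are left with $\cO(M)$ chains of consecutive edges. Each chain can be cut into $\cO(M+1)$ pieces, in such a way that a piece to which a short leaf is attached stays in some $D(p,2\rho)$. It is enough to show that at most ten short leaves are attached to such a piece.

The type $(j,k)$ of the piece is regular, and the values $\lambda_j(p)$, $\lambda_k(p)$ do not change along it. Its tangent thus stays close to a fixed direction. An attachment modifying $j$ comes from one of the three leaves $\ell_1,\ell_2,\ell_3$ of a given ramification point. Two of them, say $\ell_2$ and $\ell_3$, are uniformly transversal to that direction, and the piece meets each of them at most once. In the complement of $\ell_2\cup\ell_3$ the two sheets are single-valued, and an attachment on $\ell_1$ always replaces the same one of them by the other. So there are at most three attachments on $\ell_1$, and five in all. The same holds for $k$.

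We conclude by induction on the number of leaves, keeping track of $s$ along each arc. By (a) and completeness, a trajectory continuing a tree up to mass $M$ is a compact analytic arc. Two such arcs meet along finitely many points and sub-arcs. All the trees obtained by merging along a common sub-arc lie on one trajectory, with the same function $s$, since the orientations agree. Hence each step adds finitely many arcs.
\end{proof}

We fix such a $\theta$ from now on. For $M\geq1$, the arcs in (c) form a finite graph $\cG$ with oriented edges. We count among its vertices the turning points, the ends of the arcs, their isolated intersections and their real points. By \eqref{ends}, there is $C_*$ independent of $M$ such that $\cG$ lies in the interior of
$$
\Omega_M:=\{|x|\leq R\,;\ |x-w|\geq C_*^{-1}M^{-1/\kappa_w}\mbox{ for all }w\},\qquad R:=C_*M^{1/\kappa_\infty}.
$$
This is the value of $R$ that we use in \eqref{contours}.

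The closed discs of radius $\eps$ around the turning points are called {\it cores}. We define $\eps$-{\it trees} like Stokes trees, except that a leaf may start from any point of a core, with a singular type.

\begin{lemma}
\label{epstrees}
Let $M$ and $\delta'>0$ be fixed. For $\eps$ small enough, the root of every $\eps$-tree of mass $\leq M$, regarded with its type as a point of $\Sigma\times\Sigma$, is within $\delta'$ of the root of a Stokes tree of mass $\leq M$ (possibly a leaf of length zero).
\end{lemma}

\begin{proof}
Consider $\eps$-trees of mass $\leq M$ with a fixed number of leaves, and let $\eps\to0$. By the Ascoli theorem for ${\rm dist}$, a subsequence converges together with its lifts, and the limit edges are trajectories away from $T$. If a point of the limit lies in $T$, the subtree ending there has mass zero, by the first condition imposed on $\theta$. This subtree is a single leaf, since two leaves cannot merge near their common origin. The limit is therefore a Stokes tree, with the same number of leaves.

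Let $n_0$ be the bound in Lemma \ref{graph}(c). An $\eps$-tree with more than $n_0$ leaves has a subtree whose number of leaves is in $(n_0,2n_0]$. By the above, this is impossible for small $\eps$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{generic}}

We set $W:=E_0q-\widetilde V$ or $W:=-\widetilde H$, and
$$
F(x,v):=\det(v-W(x))=v^N+\sum_{l=1}^N f_l(x)v^{N-l},\qquad \deg f_l\leq ld.
$$
Then $\Sigma$ is given by $F(x,q\xi^2)=0$ or $F(x,q\xi)=0$, respectively.

Take for $W$ the matrix with generic diagonal entries $W_j$ and with all its other entries equal to a small $\epsilon\neq0$. Each of the $d\binom N2$ zeros of the differences $W_j-W_k$ splits into two simple zeros of the discriminant of $F$. So this discriminant and $F(x,0)$ have maximal degree, and their zeros are simple, mutually distinct and distinct from those of $q$. These algebraic conditions therefore hold for almost every $W$. They imply all our assumptions except those on $Z$.

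At the same matrix, the map $W\mapsto F$ is a submersion. Indeed, after rescaling and as $\epsilon\to0$, the diagonal and the symmetric off-diagonal variations of $W$ produce the polynomials
$$
p_j\prod_{l\neq j}(v-W_l),\quad \deg p_j\leq d\,;\qquad p_{jk}\prod_{l\neq j,k}(v-W_l),\quad \deg p_{jk}<d.
$$
They are independent, as one sees by evaluating a relation at the points where $v=W_j=W_k$. They span a space of dimension $N(d+1)+d\binom N2=\sum_l(ld+1)$. Hence $W\mapsto F$ is a submersion almost everywhere. As there are countably many cycles, it remains to see that $Z(\gamma)$ is a non-constant holomorphic function of $F$ when $\gamma\neq\iota\gamma$ (respectively $\gamma\neq0$).

Let $\varpi$ be a holomorphic differential on $\Sigma$ with at most simple poles at the punctures, odd under $\iota$ in the Schr\"odinger case. Define $y$ by $y\,dx=2q\xi\varpi$ (respectively $y\,dx=q\varpi$). Then $y\,dx$ is holomorphic on the affine curve $F=0$, and $y=\cO(|x|^d)$ at infinity. If $v_j(x)$ are the roots of $F$, it follows that
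$$
\dot F:=-\sum_j y(x,v_j)\frac{F(x,v)}{v-v_j}
$$
is a polynomial whose coefficient of $v^{N-l}$ has degree $\leq ld$. Under the variation $\dot F$ one has $\dot v=y$, and the variation of $\xi\,dx$ is $\varpi$. So, if $Z(\gamma)$ is constant, every differential with at most simple poles at the punctures has a zero integral over $\gamma-\iota\gamma$ (respectively $\gamma$). These differentials and their conjugates span $H^1(\Sigma;\C)$, and that class must be zero. \qed

\section{Global constructions in the complex domain}

We fix $M\geq1$ and a compact set $\cK\subset\Omega$, possibly empty, such that
\be
\label{K}
{\rm dist}(\cK,\Omega_M\cup\Gamma)\geq2M,
\ee
where $\Gamma:=\Gamma_+\cup\Gamma_-$ in the Schr\"odinger case and $\Gamma:=\R$ in the adiabatic one. A smooth matrix function $B$ on $\Omega$, which may depend on $h$, is called {\it admissible} if it is holomorphic outside $\cK$, satisfies
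$$
|B\,dx|+|dB\wedge dx|\leq h\jx^{-1},
$$
and takes its values in $\mathfrak{sp}(2N,\C)$ in the Schr\"odinger case. We study the perturbed system $\psi'=(h^{-1}A+B)\psi$, that is, the connection
$$
\nabla:=d-(h^{-1}A+B)\,dx.
$$
Its curvature $-dB\wedge dx$ is supported in $\cK$. The case $B\neq0$ will serve only to prove that the leading terms do not vanish.

For a type $(j,k)$ at $x$, let $m_{jk}(x)$ be the smallest of the following three numbers: $M$, $\frac12{\rm dist}(x,\cK)$, and the infimum of the masses of the $\eps$-trees with this root and this type. Then
\be
\label{triangle}
m_{jk}\leq m_{jl}+m_{lk}\qquad(j,k,l\mbox{ distinct}),
\ee
and, along a trajectory of type $(j,k)$, $m_{jk}$ increases at most by the mass. By Lemmas \ref{graph} and \ref{epstrees}, if $\eps$ is small then $m_{jk}=M$ on $D(p,2\eps)$ for all the regular types.

\begin{proposition}
\label{gauge}
Let $\eps$ be small enough. For $E$ close enough to $E_0$, $h$ small enough and $B$ admissible, there is a $C^1$ matrix function $g=1+\cO(h/\mu)$ on $\Omega$ such that, outside the cores,
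$$
\widetilde\nabla:=g^{-1}\nabla g=\nab-\sum_{j\neq k}\omega_{jk},
$$
with the following properties, uniformly in $E$, $h$ and $B$.

(a) $\nab$ preserves each line $L_j$, on which it equals $\pi_jd-h^{-1}\lambda_jdx+\cO(h\jx^{-1})$. It is flat outside $\cK$. In the Schr\"odinger case it preserves the symplectic form.

(b) $\omega_{jk}$ is a continuous $1$-form with values in ${\rm Hom}(L_k,L_j)$, and
$$
|\omega_{jk}(x)|\leq C\jx^{-1}e^{-m_{jk}(x)/2h}.
$$
\end{proposition}

Here $\lambda_j$, $L_j$ and $\pi_j$ are taken at the energy $E$.

\subsection{The linear problem}

In the core of $p$, we group the sheets into blocks according to the eigenvalues of $A(p)$ at $E=E_0$. The corresponding projectors $\pi_I$, of rank one or two, are holomorphic in the whole core. Let $\nabla^0$ be the connection equal to $\sum_I\pi_Id\pi_I-h^{-1}A\,dx$ for $|x-p|\leq\eps/5$, to $\sum_j\pi_jd\pi_j-h^{-1}A\,dx$ outside the discs $D(p,\eps/4)$, and to a convex combination of the two in between (the products are compositions of operators). Its curvature is bounded, supported in the cores and block diagonal. We have $\nabla=\nabla^0-\eta_0$, where $\eta_0$ and $d\eta_0$ are bounded. We let $\nabla^0$ act on matrices by commutators.

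Let $v_{jk}$ be the unit vector field directing the trajectories of type $(j,k)$. For a regular type it has a limit at $p$, which depends on the two blocks only. We modify it in the core, by convex interpolation, so that it equals this limit on $D(p,\eps/2)$. We say that a matrix-valued $1$-form $\eta$ is {\it axial} if
\begin{itemize}
\item $\pi_j\eta(v_{jk})\pi_k=0$ outside the discs $D(p,\eps/2)$, for every type;
\item $\pi_I\eta(v)\pi_J=0$ in $D(p,\eps/2)$ for all blocks $I\neq J$, where $v$ is the corresponding constant field.
\end{itemize}

Let $\cU$ be the space of $C^1$ matrix functions $u$, and $\cV$ the space of continuous matrix-valued $1$-forms $\eta$ with continuous distributional differential, for which
$$
\|u\|_{\cU}:=\sup\Big(\frac\mu h|u|+|du|\Big),\qquad \|\eta\|_{\cV}:=\sup\Big(|\eta|+\frac h\mu|d\eta|\Big)
$$
are finite. These are Banach spaces. Uniformly in $h$, the map $\nabla^0:\cU\to\cV$ is bounded, and
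\be
\label{products}
\|uu'\|_{\cU}\leq Ch\|u\|_{\cU}\|u'\|_{\cU},\qquad \|u\eta\|_{\cV}+\|\eta u\|_{\cV}\leq Ch\|u\|_{\cU}\|\eta\|_{\cV}.
\ee

\begin{lemma}
\label{linear}
There is a uniformly bounded linear map $\cH:\cV\to\cU$ such that $\eta-\nabla^0\cH\eta$ is axial, and $\cH\eta$ is off-diagonal outside the cores.
\end{lemma}

\begin{proof}
We first solve the problem in a box. By this we mean either a small flow box of some $v_{jk}$, outside the discs $D(p,\eps/4)$, with the bundle ${\rm Hom}(L_k,L_j)$, or a disc $D(p,\eps/2)$ with the bundle of matrices $\pi_Iu\pi_J$, $I\neq J$. These bundles are preserved by $\nabla^0$. In coordinates $(t,y)$ where the field is $\partial_t$, we have
\be
\label{damping}
\nabla^0_t=\partial_t+h^{-1}\alpha+\cO(1),\qquad \re\alpha\geq\mu/C.
\ee
Indeed, in the first case $\alpha=(\lambda_k-\lambda_j)dx(v_{jk})$. In the second one, the inequality holds for small $\eps$ in a basis where the nilpotent part of $A(p)$ is small.

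Let $\eta$ be compactly supported in the box, with values in its bundle, and let $u$ be the solution of $\nabla^0_tu=\eta(\partial_t)$ that vanishes upstream. By \eqref{damping}, $|u|\leq Ch\mu^{-1}\|\eta\|_{\cV}$. The distribution $f:=\eta(\partial_y)-\nabla^0_yu$ vanishes upstream and satisfies
$$
\nabla^0_tf=\big(\nabla^0\eta-(\nabla^0)^2u\big)(\partial_t,\partial_y).
$$
The right-hand side is continuous and $\cO(\mu/h)\|\eta\|_{\cV}$. Hence $f$ is continuous and $\cO(\|\eta\|_{\cV})$, so that $u\in C^1$ and $\|u\|_{\cU}\leq C\|\eta\|_{\cV}$.

Now we cover all the types by boxes of uniform size and bounded overlap. Let $\chi_\nu$ be a subordinate partition of unity, including the projections on the bundles, and let $\widetilde\chi_\nu$ be cut-off functions in the boxes, equal to $1$ on the supports of the $\chi_\nu$. Denote by $u_\nu$ the above solution for $\chi_\nu\eta$, and set
$$
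\cH_0\eta:=\sum\widetilde\chi_\nu u_\nu,\qquad \cR\eta:=\sum u_\nu\,d\widetilde\chi_\nu.
$$
Then $\eta+\cR\eta-\nabla^0\cH_0\eta$ is axial, and $\|\cR\|_{\cV\to\cV}=\cO(h)$ by \eqref{products}. We take $\cH:=\cH_0(1+\cR)^{-1}$.
\end{proof}

In the Schr\"odinger case, let $\sigma$ be the linear involution sending a matrix to the opposite of its symplectic adjoint. It commutes with $\nabla^0$, and it exchanges the types $(j,k)$ and $(\iota k,\iota j)$, which have the same field. Replacing $\cH$ by $\frac12(\cH+\sigma\cH\sigma)$, we can suppose that $\cH$ preserves $\mathfrak{sp}(2N,\C)$.

\subsection{Proof of Proposition \ref{gauge}}

For $g=e^u$ we have $g^{-1}\nabla g=\nabla^0-\omega$, with
$$
\omega=g^{-1}\eta_0g-g^{-1}\nabla^0g=:\eta_0-\nabla^0u+Q(u).
$$
By \eqref{products}, on any fixed ball of $\cU$ the map $Q$ is $\cO(h)$ in $\cV$, with a Lipschitz constant $\cO(h)$. Pointwise, $Q(u)=\cO(h/\mu)$. The equation $u=\cH(\eta_0+Q(u))$ therefore has a solution bounded in $\cU$, with values in $\mathfrak{sp}(2N,\C)$ in the Schr\"odinger case. For this solution $\omega$ is bounded and axial.

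Outside the cores, we let $\nab$ be the diagonal part of $\nabla^0-\omega$, and $\omega_{jk}:=\pi_j\omega\pi_k$. Since $v_{kj}=-v_{jk}$, we have $\omega_{jk}\wedge\omega_{kj}=0$. The curvature of $\nab$ is thus the diagonal part of that of $\widetilde\nabla$, and (a) follows.

For (b), let $\tau\in[0,\frac12]$ and $\Lambda\geq1$, and set
$$
\cN(\tau):=\sup\,e^{\tau m_{jk}/h}\min(\jx,\Lambda)^{2\tau}|\omega_{jk}|.
$$
The supremum is over all the types outside the cores, and over the off-diagonal blocks inside them (with $m=M$). It is finite and continuous in $\tau$, and $\cN(0)=\cO(1)$.

In a box, the corresponding component of $\omega$ is $f\,dy$. Computing the curvature of $\nabla^0-\omega$, we see that $\nabla^0_tf$ is the same component of
$$
\big(\omega\wedge\omega+g^{-1}(dB\wedge dx)g\big)(\partial_t,\partial_y).
$$
We integrate this equation backwards during a fixed small time. For a singular type we stop earlier if the core is reached; there $m=0$ and $f=\cO(1)$. Outside the cores, the parallel transport along a piece of trajectory of mass $m'$ is $\cO(e^{-3m'/4h})$, while the weight grows at most by $Ce^{m'/2h}$. For a regular type near a core, $m$ is constant and we use \eqref{damping}. In both cases the weighted transport during a time $t$ is $\cO(e^{-t/Ch})$. By \eqref{triangle} and the boundedness of the diagonal blocks of $\omega$, the weighted size of $\omega\wedge\omega$ is $\cO(\cN+\cN^2)$. On $\cK$ the weight is bounded. We obtain
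$$
\cN(\tau)\leq C_1+Ch\big(\cN(\tau)+\cN(\tau)^2\big),
$$
with constants independent of $\tau$, $\Lambda$ and $h$, and we may assume $\cN(0)\leq C_1$. For $h$ small, continuity gives $\cN(\frac12)\leq2C_1$. Letting $\Lambda\to\infty$, we get (b). \qed

\section{Connection formulas and monodromy conditions}
\label{connection}

For an edge $e$ of $\cG$, let $\cT_e$ be the transitive closure of the set of types of the arcs containing $e$. Each element of $\cT_e$ admits $e$ as a trajectory, and is the type of a tree ending at any given point of $e$. So $1+\bigoplus_{(j,k)\in\cT_e}{\rm Hom}(L_k,L_j)$ is a unipotent group, which we denote by $U_e$.

We choose $\delta>0$ so small that the discs of radius $\delta$ around the vertices are disjoint and meet $\cG$ in stars. Around the edges we take strips of width $\ll\delta$, which are disjoint from each other and from $\R$ outside the discs of radius $\delta/2$. Then we choose $\eps\ll\delta$ by Lemma \ref{epstrees}. In this way, on $\Omega_M\cup\Gamma$ and outside the discs of radius $\delta/2$,
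\be
\label{negligible}
\omega_{jk}=\cO(\jx^{-1}e^{-M/2h}),\quad\mbox{except in the strip of an edge $e$ with $(j,k)\in\cT_e$.}
\ee
In this section, $\equiv$ means equality up to $\cO(e^{-(M/2-C\delta)/h})$, where $C$ may depend on $M$ but not on $\delta$. Parallel transports along paths of length $\cO(\delta)$ are $\cO(e^{C\delta/h})$, and multiplication by them preserves $\equiv$. At the end, $\delta$ is fixed so small that all the losses $C\delta$ are less than $M/10$.

For a path $\gamma$ in the characteristic set, lying above $\Omega_M$ and outside the cores, we denote by $X_\gamma$ the parallel transport of $\nab$. It is invariant under homotopy, and
\be
\label{X}
X_\gamma=G_\gamma\,e^{iZ(\gamma,E)/h}(1+\cO(h)).
\ee

\begin{proposition}
\label{rules}
For each edge $e$ there is a $\nab$-parallel section $K_e$ of $U_e$ with the following properties.

(a) The transport of $\widetilde\nabla$ across the strip of $e$, from right to left, is $\equiv$ that of $\nab$ with the factor $K_e$ inserted.

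(b) If $e$ starts from a turning point, each entry of $K_e$ of type $(j,k)\in\cT_e$ is $\equiv-X_\gamma$, where $\gamma$ goes back along $e$, turns once counterclockwise around the core, and returns along $e$.

(c) For any $e$, each off-diagonal entry of $K_e$ is $\equiv\sum n_\gamma X_\gamma$. The sum is over finitely many paths associated with Stokes trees, and the integers $n_\gamma$ do not depend on $h$, $E$, $B$.

(d) If $\gamma$ is a fixed cycle with $Z(\gamma)=0$, then $X_\gamma\equiv G_\gamma=\pm1$.
\end{proposition}

\begin{proof}
By \eqref{negligible} and the Duhamel formula, the transport across the strip at a point $y\in e$ is given, up to $\equiv$, by an element $K_e(y)$ of $U_e$. Since $\widetilde\nabla$ is flat, the elements obtained at two points at distance $\leq\delta$ agree up to $\equiv$ after transport by $\nab$. In the direction of $e$ this transport is bounded on $U_e$, so that the errors are not amplified. We thus get (a), by defining $K_e$ from its value where $e$ leaves the disc around its initial vertex.

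The monodromy of $\widetilde\nabla$ around a turning point $p$ is trivial. The only edges at $p$ are the leaves issuing from it, so that this condition splits along the blocks. For a block of rank one, it says that $X\equiv1$ around the core. For a block of rank two, we number the three leaves counterclockwise. On each of them we order the two sheets as (target, source); these roles are exchanged from one leaf to the next. The condition reads $T_3T_2T_1\equiv1$, with
$$
T_n=\begin{pmatrix}0&\alpha_n\\ \beta_n&0\end{pmatrix}\begin{pmatrix}1&s_n\\0&1\end{pmatrix},
$$
where $s_n$ is the entry attached to the $n$-th leaf, and $\alpha_n$, $\beta_n$ are the transports of $\nab$ to the next one. The first row of $T_2T_1\equiv T_3^{-1}$ gives
$$
s_3\equiv-\alpha_2\beta_1\alpha_3,\qquad s_1\equiv(\beta_3\alpha_2\beta_1)^{-1}.
$$
The first relation and its cyclic permutations are (b). Comparing $s_1\equiv-\alpha_3\beta_2\alpha_1$ with the second one, we find that $X\equiv-1$ on the circle of $\Sigma$ around the ramification point.

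Consequently $X_\gamma\equiv\pm1$ if $\gamma$ is homologous to zero in $\Sigma$. With \eqref{X} and (B2), this proves (d) in the adiabatic case. In the Schr\"odinger case the symplectic form pairs $L_j$ with $L_{\iota j}$, and it is preserved by $\nab$. Hence $X_\gamma X_{\iota\gamma}=1$. If $Z(\gamma)=0$, then (A4) gives $X_\gamma^2=X_{\gamma-\iota\gamma}\equiv\pm1$, and (d) follows again from \eqref{X}.

At any other vertex, the triviality of the monodromy reads
\be
\label{vertex}
\prod_eK_e^{\pm1}\equiv1.
\ee
The product is taken in cyclic order, with the sign $+$ for outgoing edges and $-$ for incoming ones. All the factors are triangular for the partial order of Lemma \ref{graph}(b), and a given type belongs to at most one outgoing and one incoming edge. The $(j,k)$ entry of \eqref{vertex} is the outgoing entry of this type, minus the incoming one, plus an integer combination of products of entries along chains $j,l_1,\dots,l_n,k$ with $n\geq1$. By induction on the maximal length of such a chain, each outgoing entry is $\equiv$ an integer polynomial in the incoming ones, without constant term. This polynomial depends only on $\cG$ and on the sets $\cT_e$.

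We substitute these polynomials repeatedly, using (b) whenever a leaf is reached. Every entry is $\cO(e^{C\delta/h})$ at the origin of its edge. Its transport along the whole edge gains a factor $e^{-c_0/h}$, with $c_0>0$ independent of $\delta$. After $\lceil M/c_0\rceil$ substitutions, the monomials that still contain an unknown entry are thus $\equiv0$. Each of the others is $\pm X_\gamma$, where $\gamma$ is the path of a Stokes tree. This proves (c).
\end{proof}

\section{Existence and location of resonances}

We are now in the Schr\"odinger case, with $|\re E-E_0|\leq2\delta_0$ and $|\im E|\leq2C_0h$, where $\delta_0\ll\eps$.

On each ray of $\Gamma_\pm$, the real parts of the $\lambda_je^{\pm i\pi/4}$ stay away from zero. The $L^2$ solutions on the ray thus form a space of dimension $N$. At $x=\pm R$ it is a graph over the sum of the $N$ corresponding lines $L_j$, and the vectors \eqref{frame} provide it with a basis, holomorphic in $E$. Let $\W_\pm(E)$ be the Wronskian of the two bases attached to $\Gamma_\pm$. When $B=0$, the zeros of $\W_+$ are the resonances, and those of $\W_-$ are their conjugates.

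Let $\Pi:=Z(H_1(\Sigma;\Z))\subset\C$ be the group of periods, and $\cA_0:=\cA(E_0)$. We write the elements of the group ring $\Z[\Pi]$ as finite sums $\sum n_\zeta Y^\zeta$. For $\zeta=Z(\gamma)$, the function $\zeta(E):=Z(\gamma,E)$ is well defined by (A4). Setting $Y^{Z(\gamma)}:=X_\gamma/G_\gamma$ on a basis of the free abelian group $\Pi$, we obtain a character of $\Pi$, depending on $(h,E,B)$. It satisfies
\be
\label{Y}
Y^\zeta=e^{i\zeta(E)/h}(1+\cO(h)),
\ee
and $X_\gamma Y^{-Z(\gamma)}\equiv G_\gamma$ for every fixed cycle, by Proposition \ref{rules}(d).

\begin{proposition}
\label{wronskian}
There are two elements of $\Z[\Pi]$, independent of $h$, $E$, $B$, of the form
$$
D_\pm=1+Y^{2\cA_0}+\sum_{\im\zeta>0}n_\zeta^\pm Y^\zeta,
$$
such that the quotient $\Delta_\pm$ of $\W_\pm$ by a non-vanishing holomorphic function satisfies
$$
\Delta_\pm(E)=(1+\cO(h))D_\pm(Y)+\cO(e^{-M/3h}).
$$
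\end{proposition}

\begin{proof}
We work with $\widetilde\nabla$. By \eqref{negligible} and the stability of exponential dichotomies, the two spaces of $L^2$ solutions are, at $x=\pm R$, sums of lines $L_j$ up to $\cO(e^{-M/2h})$. So we have to compute one matrix element of the transport from $-R$ to $R$ in $\bigwedge^N\C^{2N}$. The initial and the final set of sheets both contain one sheet of each level. It is the sheet growing to the right if the level is closed at infinity, and the sheet $\xi=\mp\sqrt{E-V_j}$ if it is open.

We follow the real axis, avoiding the real vertices along half-circles of radius $\delta$. On a real segment $[y,x]$, the transport of $\nab$ in $\bigwedge^N\C^{2N}$ is $\cO(e^{\Theta(x,y)/h})$, where
$$
\Theta(x,y):=\int_y^x\sum_j\sqrt{(V_j(t)-\re E)_+}\,dt.
$$
That of $\widetilde\nabla$ differs from it by $\cO(e^{(\Theta(x,y)-M/2)/h})$. On the half-circles we use Proposition \ref{rules}. Up to $\cO(e^{(\Theta(R,-R)-M/2+C\delta)/h})$, the matrix element is therefore a fixed integer combination of monomials $X_\gamma$, where the $\gamma$ are chains with the same boundary.

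At $E=E_0$, the exponential rate of a monomial is at most $\Theta(R,-R)$ minus the sum of the masses of the trees that it contains, computed with their roots at the real vertices. It equals $\Theta(R,-R)$ only if these trees are leaves of length zero at real turning points. Such leaves do not mix the levels, and each level must then follow its growing sheet wherever it is closed. So the terms of maximal rate can be computed level by level.

At a real turning point, one leaf is close to the forbidden half-axis. We take the half-circle that avoids it, and so meets exactly one leaf. The continuation of the growing sheet is the source of this leaf if the forbidden side is on the left, and its target otherwise. By Proposition \ref{rules}(b), and since $X\equiv-1$ around the ramification point, the term created by the leaf is the continuation along the other half-circle. Thus, on entering an allowed interval, the growing sheet gives the sum of its two continuations. On leaving it, each oscillating sheet contributes its continuation to the growing one.

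A level with no bounded allowed interval therefore gives a single monomial. The level $j_0$ gives two. One passes above $a$ and below $c$, and the other below $a$ and above $c$. Their ratio is $X_\gamma$, where $\gamma$ is a lift of a figure of eight around $a$ and $c$. For this cycle $Z(\gamma)=2\cA_0$, and $G_\gamma=1$ by \eqref{frame}. Dividing by the leading part \eqref{X} of one of the two maximal terms, we obtain the result.
\end{proof}

In particular $\Delta_\pm=1+e^{2i\cA(E)/h}+\cO(h)$. By the Rouch\'e theorem and the Cauchy inequalities, the zeros of $\Delta_\pm$ are simple, they are of the form
\be
\label{zeros}
E_k^\pm=e_k+\cO(h^2),
\ee
and $\Delta_\pm'=-2ih^{-1}\cA'(e_k)(1+\cO(h))$ at distance $\cO(h^2)$ from $e_k$. For $B=0$, this gives the description of ${\rm Res}(P)$ in Theorem \ref{main}, and \eqref{reE}.

\section{Precise asymptotics of resonances}

\subsection{Reduction to a non-vanishing statement}

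Every monomial $Y^\zeta$ can be written $\pm Y^{\zeta'}+(1+Y^{2\cA_0})Q_\zeta$, with $0\leq\re\zeta'<2\cA_0$, where all the exponents involved have the same imaginary part. Replacing $1+Y^{2\cA_0}$ by $D_+$ leaves a remainder whose exponents have their imaginary parts increased by at least a fixed amount. Applying this finitely many times to $D_--D_+$, we get
\be
\label{division}
D_-=Q_0D_+-\Phi+\Phi'
\ee
in $\Z[\Pi]$. Here the exponents of $Q_0-1$ satisfy $\im\zeta>0$, those of $\Phi'$ satisfy $\im\zeta>M/4$, and those of $\Phi$ satisfy
$$
0\leq\re\zeta<2\cA_0,\qquad 0<\im\zeta\leq M/4.
$$
We evaluate \eqref{division} at $E_k^+$, and we expand $\Delta_-$ around $E_k^-$. If $\delta_0$ is small enough, there is $M'>M/4$ such that, for all admissible $B$,
\be
\label{difference}
E_k^+-E_k^-=\frac h{2i\cA'(e_k)}(1+\cO(h))\Phi(Y)+\cO(e^{-M'/h}).
\ee

\begin{proposition}
\label{nonzero}
If $M$ is large enough, then $\Phi\neq0$.
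\end{proposition}

Theorem \ref{main} follows from this proposition. Indeed, fix such an $M$, and let $n_\nu Y^{Z(\gamma_\nu)}$ be the terms of $\Phi$ whose exponent has the smallest imaginary part. For $\delta_0$ small, the other terms and the error in \eqref{difference} are $\cO(h^2e^{-S(e_k)/h})$. When $B=0$, the left-hand side of \eqref{difference} is $2i\im E_k$, and \eqref{imE} results from \eqref{Y} and \eqref{zeros}.

\subsection{An approximate point interaction}

The next lemma covers both the Schr\"odinger and the adiabatic case.

\begin{lemma}
\label{bump}
Let $x_1\in\R$ and $\ell\geq1$. For $M$ large enough, there exist a compact set $\cK$ satisfying \eqref{K}, a smooth function $\chi$ equal to $1$ on $\Omega_M\cup\Gamma$, and a rational function $b$ depending on $h$, with the following properties as $h\to0_+$.

(a) $b\geq0$ on $\R$, $\int_\R b\leq1$, and $\int_{|x-x_1|\leq h/\ell}b\geq1-C/\ell-o(1)$, with an absolute constant $C$.

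(b) $B=t\chi bJ$ is admissible if $t\in\C$, $|t|\leq e^{-M/10h}$, and $J=\cO(1)$ is a constant matrix (in $\mathfrak{sp}(2N,\C)$ in the Schr\"odinger case).

(c) In the Schr\"odinger case, the integral of $|b|$ on $\Gamma$, outside any fixed neighbourhood of $x_1$, is exponentially small.
\end{lemma}

\begin{proof}
If $q$ has zeros, let $w$ be one of them with $\im w>0$, and set $\rho:=C_2^{-1}M^{-1/\kappa_w}$. Otherwise, set $\rho:=C_2M^{1/\kappa_\infty}$ and $w:=x_1+4i\rho$. Let $\cK$ be the union of the annuli of radii $\rho$ and $2\rho$ around $w$ and $\bar w$. By \eqref{ends}, it satisfies \eqref{K} if $C_2$ is large, independently of $M$. We take $\chi=0$ in the two inner discs and $\chi=1$ outside the two outer ones.

Define $\phi(x)$ and $n$ by
$$
e^{i\phi(x)}=\frac{x-w}{x-\bar w}\cdot\frac{x_1-\bar w}{x_1-w},\qquad n:=\Big\lceil\frac{\ell^2}{h\phi'(x_1)}\Big\rceil,
$$
so that $\phi'=2\im w/((x-w)(x-\bar w))$, and set
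$$
b:=\frac1{2\pi n}\,\frac{\sin^2(n\phi/2)}{\sin^2(\phi/2)}\,\cos^{2n}(\phi/2)\,\phi'.
$$
The Fej\'er kernel has total mass $1$, and mass $\cO(1/\ell)$ outside $|\phi|\leq\ell/2n$. This gives (a). Part (c) is due to the factor $\cos^{2n}(\phi/2)$; on the rays of $\Gamma$, note that $\phi$ is close to its real limit at infinity when $R$ is large.

Finally, $b/\phi'$ is a Laurent polynomial in $e^{i\phi}$, of degree less than $2n$ and with coefficients bounded by $1$. On the support of $\chi$ it is thus $\cO(e^{C\ell^2\log M/h})$ in the first case, and $\cO(e^{C\ell^2\sqrt M/h})$ in the second, with $C$ independent of $M$. Both are $\cO(e^{M/20h})$ for large $M$, and (b) follows.
\end{proof}

\subsection{Proof of Proposition \ref{nonzero}}

We take $h=h_k$, so that $e_k=E_0$, and we write $E=E_0+hz$. We fix an interval $I\subset(a,c)$ with centre $x_1$, such that neither $x_1$ nor the ends of $I$ are roots of Stokes trees. The component of $\{V_1\leq E_0\}$ containing $x_1$ is unbounded, and by symmetry we may assume that it is unbounded to the right.

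Let first $B=0$. The proof of Proposition \ref{wronskian}, stopped at $x_1$, shows that the two spaces of solutions defining $\W_\pm$ are, at $x_1$ and up to $\cO(h)$, direct sums of one line for each level. Let $e_\pm$ and $f_\pm$ be the vectors $\xi^{-1/2}(e,\pm i\xi e)$, $\xi>0$, of the levels $j_0$ and $1$ at $x_1$. The corresponding lines are spanned by
$$
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{\mbox{from the left}}&\multicolumn{2}{c}{\mbox{from the right}}\\ \hline
\W_+&e_-+r_Le_+&f_-+\varrho f_+&e_++r_Re_-&f_+\\
\W_-&e_-+r_Le_+&f_++\varrho^*f_-&e_++r_Re_-&f_-
\end{array}
$$
Here $r_Lr_R=e^{2i\cA'(E_0)z}$. If the level $1$ has no turning point to the left of $x_1$, then $\varrho=\varrho^*=0$, and otherwise $\varrho^*=1/\varrho$. The non-zero coefficients are of the form $e^{i(\varphi+\varphi'z)}$, with $\varphi$ real and $\varphi'$ a fixed real number. Replacing $f_\pm$ by $\pm if_\pm$ if necessary, we can suppose that $\re(\varrho/r_L)\geq0$ at $z=0$. For each of the other levels, the two lines are uniformly transversal.

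Let $J\in\mathfrak{sp}(2N,\C)$ be defined by $Je_\pm=\pm f_\pm$, $Jf_\pm=\pm e_\pm$, and $J=0$ on the other levels. Consider the model determinant formed with the lines from the right, and the images under $e^{tJ}$ of the lines from the left. A direct computation shows that its zeros are given, for $\W_+$ and $\W_-$ respectively, by
$$
r_R\big(r_L\cosh^2t+\varrho\sinh^2t\big)=1,\qquad r_R^{-1}\big(r_L^{-1}\cosh^2t+\varrho^*\sinh^2t\big)=1.
$$
For small $t$, each equation has a simple root $z_\pm^0(t)$ near $0$, and
\be
\label{model}
2i\cA'(E_0)\big(z_+^0-z_-^0\big)=-2t^2\big(1+\re(\varrho/r_L)|_{z=0}\big)+\cO(t^4).
\ee

Now we take $B=tbJ$ on $\Gamma_\pm$, with $|t|\leq1$. Although this is not admissible, Lemma \ref{bump}(c) shows that $\W_\pm$ is still defined, and it is holomorphic in $(z,t)$. We claim that, after normalization, it equals the model determinant up to $\cO(1/\ell)+o(1)$, where the constant in $\cO(1/\ell)$ does not depend on $M$.

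Indeed, for $-R\leq y\leq x\leq R$ and any $\epsilon>0$, the unperturbed propagator in $\bigwedge^N\C^{2N}$ is $\cO(e^{(\Theta(x,y)+\epsilon)/h})$. This follows by diagonalizing $A$ outside small neighbourhoods of the turning points. So, by Lemma \ref{bump}(c), the part of the perturbation outside $I$ has an exponentially small relative effect. Inside $I$, the propagator multiplied by $e^{-\Theta(x,y)/h}$ is bounded, and its generator is $\cO(1/h)$. By Lemma \ref{bump}(a) and the Duhamel formula, we can drop the perturbation for $|x-x_1|>h/\ell$, and the unperturbed generator for $|x-x_1|\leq h/\ell$, at the cost of $\cO(1/\ell)+o(1)$. What remains is the factor $e^{tJ}$ at $x_1$, up to the same error. The claim is proved.

We fix $\ell$ large. By the Rouch\'e theorem, the zeros $z_\pm(t)$ of $\W_\pm$ near $0$ are holomorphic in a fixed disc, and close to $z^0_\pm(t)$ there. By \eqref{model} and the Cauchy inequalities,
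\be
\label{lower}
|(z_+-z_-)''(0)|\geq1/\cA'(E_0)
\ee
for all large $M$ and all small enough $h=h_k$.

Suppose that $\Phi=0$ for such an $M$. For $|t|\leq e^{-M/10h}$, the matrix $t\chi bJ$ is admissible, and $\Phi$ does not depend on it. Then \eqref{difference} gives $z_+(t)-z_-(t)=\cO(e^{-M/4h})$ in this disc, and therefore
$$
(z_+-z_-)''(0)=\cO\big(e^{-M/4h}e^{M/5h}\big).
$$
This contradicts \eqref{lower}. Proposition \ref{nonzero} and Theorem \ref{main} are proved. \qed

\section{Asymptotics of the transition probabilities}

We prove Theorem \ref{dykhne}. For $B$ admissible, let $U_B$ be the propagator of $\psi'=(-ih^{-1}H+B)\psi$, and set
$$
\cT(B):=\limsup_{x\to+\infty}\|\pi_j(x)U_B(x,-x)\pi_k(-x)\|.
$$
There is no real turning point, and the transport of $\nab$ along any real interval is unitary up to $\cO(h)$. Moreover $g\to1$ at infinity, and the off-diagonal part of $\widetilde\nabla$ is $\cO(e^{-M/2h})$ in $L^1(\R\setminus[-R,R])$ by \eqref{negligible}. We follow $[-R,R]$ as in section 6, and apply Proposition \ref{rules}. This gives
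\be
\label{amplitude}
\cT(B)=(1+\cO(h))\Big|\sum_\gamma n_\gamma X_\gamma\Big|+\cO(e^{-M/3h}),
\ee
where the sum is over finitely many paths from the level $k$ at $-R$ to the level $j$ at $R$, and the integers $n_\gamma$ do not depend on $B$. Each path contains at least one tree, so that $\im Z(\gamma)>0$. By Proposition \ref{rules}(d) we can group the terms, and suppose that the actions are distinct and the $n_\gamma$ are non-zero.

We claim that, for $M$ large, at least one of these paths satisfies $\im Z(\gamma)\leq M/4$. Otherwise we would have $\cT(B)=\cO(e^{-M/4h})$ for every admissible $B$, including $B=0$. Take $B=t\chi bJ$ as in Lemma \ref{bump}, with $t=e^{-M/10h}$ and with $J=\pi_j(x_1)J\pi_k(x_1)$ of norm one. Since $U$ is unitary,
$$
U_B(x,-x)=U(x,-x)+t\int_{-x}^xb(y)\,U(x,y)JU(y,-x)\,dy+\cO(t^2).
$$
By Lemma \ref{bump}(a), the integral is $U(x,x_1)JU(x_1,-x)+\cO(1/\ell)+o(1)$. By the usual adiabatic theorem, $\pi_l(x)U(x,y)=U(x,y)\pi_l(y)+\cO(h)$ uniformly. If $\ell$ has been fixed large enough, we obtain $\cT(B)\geq t/2-\cT(0)$, which is a contradiction.

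We fix such an $M$, keep in \eqref{amplitude} with $B=0$ the terms for which $\im Z(\gamma)$ is minimal, and use \eqref{X}. Moving the ends of the paths to $x=0$ along the real axis multiplies all these terms by the same number of modulus one. Since ${\mathcal P}_{jk}=\cT(0)^2$, Theorem \ref{dykhne} follows. \qed

\end{document}
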